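\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\cc}{\twoheadrightarrow}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\ms}[1]{{}^{\mu}{#1}}
\newcommand{\bF}{\mathbf F}
\newcommand{\bR}{\mathbf R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cat}{{}^{\frown}}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}

\title{Chang's conjecture $(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$\\
is weaker than a strong cardinal}
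\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chang's conjecture $(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ is known to be
consistent relative to a huge cardinal. We obtain it, together with GCH, from
a cardinal $\kappa$ which is $(\kappa+\omega_1+2)$-strong. Schindler's lower
bound for the same theory is $o(\kappa)=\kappa^{+\omega}$. It follows that the
theory does not yield an inner model with a Woodin cardinal, which answers a
question of Adolf.
\end{abstract}

\tableofcontents

\section{Introduction}

For infinite cardinals $\rho<\mu$, Chang's conjecture
$(\mu^+,\mu)\cc(\rho^+,\rho)$ asserts that for every function
$F\colon(\mu^+)^{<\omega}\to\mu^+$ there is a set $Y\subseteq\mu^+$, closed
under $F$, with $|Y|=\rho^+$ and $|Y\cap\mu|=\rho$.

The first instance, $(\omega_2,\omega_1)\cc(\omega_1,\omega)$, is
equiconsistent with an $\omega_1$-Erd\H os cardinal by work of Silver and
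Donder; see \cite{KM,DJK}. The next instance,
$(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$, was obtained from a huge cardinal
by Kunen's method \cite{Ku78}, as extended by Laver. Core model theory has
produced only much smaller cardinals from it, and Adolf
\cite[Question~1]{Ad} asked whether, under GCH, it implies the existence of an
inner model with a Woodin cardinal. We show that it does not, and that its
strength is close to the known lower bound.

We need two definitions to state the theorem.

\begin{definition}
A cardinal $\kappa$ is \emph{$\alpha$-strong} if it is the critical point of
an elementary embedding $j\colon V\to M$ with $V_\alpha\subseteq M$ and
$j(\kappa)>\alpha$.
\end{definition}

\begin{definition}\label{def:ax}
The axiom $\Ax$ states that there is a filter meeting any given $\omega_2$
dense subsets of $Q$, whenever $Q$ is a partial order of size at most
$\omega_2$ with the following properties.
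\begin{enumerate}
\item[(a)] Any two compatible conditions have a greatest lower bound.
\item[(b)] Every descending $\omega$-sequence has a greatest lower bound.
\item[(c)] For every sequence $\seq{p_\xi\mid\xi<\omega_2}$ in $Q$ there are a
club $C\subseteq\omega_2$ and a regressive function $r$ such that $p_\xi$ and
$p_{\xi'}$ are compatible whenever $\xi,\xi'\in C$ have cofinality $\omega_1$
and $r(\xi)=r(\xi')$.
\end{enumerate}
\end{definition}

Shelah \cite{Sh} proved that, under GCH, a countably closed $\omega_2$-c.c.\
forcing of size $\omega_3$ forces $\mathrm{CH}+2^{\omega_1}=\omega_3+\Ax$.
Only the instances of GCH below $\omega_3$ are needed.

\begin{theorem}[Main Theorem]\label{thm:main}
Suppose that $\kappa$ is $(\kappa+\omega_1+2)$-strong.
\begin{enumerate}
\item Some set generic extension of $V$ has an inner model of
\[
\mathrm{ZFC}+\mathrm{GCH}+(\omega_3,\omega_2)\cc(\omega_2,\omega_1).
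\]
\item Assume also $\mathrm{CH}$ and $\Ax$, and let $\mu$ be regular with
$\omega_2\le\mu<\kappa$. Then some set generic extension of $V$ has an inner
model of $\mathrm{ZFC}+\mathrm{CH}+(\mu^+,\mu)\cc(\omega_2,\omega_1)$ with the
same cardinals as $V$ up to and including $\mu$. If $\mu=\omega_2$ then this
model satisfies $\mathrm{GCH}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
If the theory
$T=\mathrm{ZFC}+\mathrm{GCH}+(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ is
consistent, then it does not prove that there is an inner model with a strong
cardinal or with a Woodin cardinal.
\end{corollary}

\begin{proof}
If $\delta$ is strong or Woodin, then $V_\delta$ is a model of ZFC in which
some $\kappa$ is $(\kappa+\omega_1+2)$-strong. By Theorem~\ref{thm:main}, an
inner model with such a $\delta$ therefore gives $\mathrm{Con}(T)$. Now apply
the second incompleteness theorem.
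\end{proof}

\subsection{Comparison with earlier work}

Eskew and Hayut \cite{EH} lowered the upper bound for
$(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ to below a huge cardinal, although
not as far as an almost huge cardinal; see the discussion in \cite{Es}. They
also obtained $(\omega_4,\omega_3)\cc(\omega_2,\omega_1)$ from a
$(+2)$-subcompact cardinal. The cases $\mu=\omega_2$ and $\mu=\omega_3$ of
Theorem~\ref{thm:main} bring both principles below one strong cardinal.

In the other direction, Schindler \cite{Sc2} showed that CH and
$(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$ give an inner model with
$o(\kappa)\ge\kappa^{+\omega}$, and Cox \cite{Co} obtained a weak repeat
measure without CH. Under GCH our hypothesis is witnessed by an extender of
length $\kappa^{+\omega_1+2}$. For $2\le n<\omega$, Schindler \cite{Sc1}
derived an inner model with a strong cardinal from
$(\omega_{n+2},\omega_{n+1})\cc(\omega_{n+1},\omega_n)$ and
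$2^{\omega_{n-1}}=\omega_n$. Corollary~\ref{cor} shows that his restriction to
$n\ge2$ is necessary.

The proof uses several known techniques. The equivalence relation of
Subsection~\ref{sec:equiv} is a version of the one in Gitik's short extender
forcing \cite{Gi}. Its form for arbitrary countable index sets, with parameter
sets that grow with the index, is due to Mitchell \cite{Mi}. He combined it
with forcing over countably generated hulls of an iterated ultrapower to obtain
indiscernibles for the Chang model $L({}^\omega\Ord)$. Our
Lemma~\ref{lem:inv} is an indiscernibility result of the same kind, proved
without forcing and allowing quantifiers over uncountable sequences.
Lemmas~\ref{lem:comm} and~\ref{lem:kunen} are variants of lemmas of Kunen
\cite{Ku73}, and versions for iterations also appear in \cite{Mi}. The collapse
in Subsection~\ref{sec:collapse}, and the use of a forcing axiom to find a
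master condition for it, follow Silver's proof of
$(\omega_2,\omega_1)\cc(\omega_1,\omega)$.

\subsection{Notation}

We write $\ms Y$ for the functions from $\mu$ to $Y$. An ordinal is identified
with the corresponding constant function, so that $X\cap\theta$ makes sense for
$X\subseteq\ms\theta$. A function is given the value $0$ outside its domain.

If an embedding $k$ is defined from a set parameter and $i$ is elementary, then
$i(k)$ is the embedding defined in the target of $i$ from the image of that
parameter. Thus $i(k)\circ i=i\circ k$. Products of ultrafilters are taken with
the first coordinate outermost: $Y\in U\otimes U'$ if and only if
$\{y\mid\{z\mid(y,z)\in Y\}\in U'\}\in U$.

\section{The upper bound}\label{sec:upper}

Part~1 of Theorem~\ref{thm:main} follows from part~2. Indeed, countably closed
forcing of size less than $\kappa$ gives GCH below $\omega_3$, and then CH and
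$\Ax$. By the L\'evy--Solovay lifting argument, $\kappa$ remains
$(\kappa+\omega_1+2)$-strong.

From now on we assume CH, fix $\kappa$ and $\mu$ as in part~2, and set
\[
\lambda=|V_{\kappa+\omega_1+1}|,\qquad\theta=\lambda^+.
\]
Note that $\lambda^\kappa=\lambda$. In the final model $\theta$ will be $\mu^+$.

\subsection{Definition of the language}

\begin{definition}
Our \emph{formulas} have variables $v_n$, for $n<\omega$, which range over
$\ms\Ord$. The atomic formulas are $v_n(\nu)=\alpha$, for $\nu<\mu$ and
$\alpha\in\Ord$. The formulas are closed under negation, under the disjunction
of any set of formulas, and under the quantifiers $\exists v_n\in\ms\beta$ for
ordinals $\beta>0$.

A formula is \emph{canonical} if it is an element of $L_{\theta^{++}}$ which is
definable there from $\mu$, $\theta$ and $\theta^+$.
\end{definition}

We regard an assignment of the variables as a function from $\omega\times\mu$
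to $\Ord$. Satisfaction is evaluated in $V$, and it is absolute to inner models
which are closed under $\mu$-sequences. If $i$ is an elementary embedding with
critical point above $\mu$ and $\varphi$ is a formula, then $i(\varphi)$ is
again a formula.

\subsection{Outline of the proof}

The theorem will be deduced from the following lemma.

\begin{lemma}[Main Lemma]\label{lem:main}
There are a set $X\subseteq\ms\theta$ and an increasing sequence
$\seq{\eta_\xi\mid\xi<\omega_2}$ of ordinals in $X$, each of cofinality
$\kappa^+$, with the following properties.
\begin{enumerate}
\item Suppose that $\varphi$ is canonical and $x_n\in X$ for $1\le n<\omega$.
If $\varphi(y,x_1,x_2,\dots)$ holds for some $y\in\ms\theta$, then it holds for
some $y\in X$.
\item $\omega_1\subseteq X$, and $|X\cap\ms{\eta_\xi}|=\omega_1$ for all
$\xi<\omega_2$.
\item $X\cap\theta\subseteq\sup_{\xi<\omega_2}\eta_\xi$, and if
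$\cf(\xi)=\omega_1$ then $X\cap\eta_\xi\subseteq\sup_{\xi'<\xi}\eta_{\xi'}$.
\end{enumerate}
\end{lemma}

Thus $X\cap\theta$ has order type $\omega_2$ and meets $\mu$ in a set of size
$\omega_1$. It need not be closed under arbitrary functions in $V$. For this
reason our model will be $L[H]$, rather than $V[H]$, where $H$ is generic for a
collapse of $\theta$ to $\mu^+$.

To construct $X$ we choose $\omega_2$ extenders on $\kappa$. Each countable set
$A$ of them gives an iterated ultrapower, and a set $X_A$ of $\omega_1$
sequences represented in it. Clause~1 rests on two facts. First, the truth of a
formula about such sequences depends only on a small amount of information about
each extender separately (Lemma~\ref{lem:inv}). Second, $X_A$ increases with $A$
(Lemma~\ref{lem:coh}).

\subsection{The collapse}\label{sec:collapse}

We now assume $\Ax$ and deduce Theorem~\ref{thm:main}(2) from the Main Lemma.

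Let $\PP$ consist of the functions $p$ such that $|\dom p|\le\mu$,
$\dom p\subseteq\theta\times\epsilon$ for some $\epsilon<\mu$, and
$p(\alpha,\iota)\in\ms{(\alpha+1)}$ for all $(\alpha,\iota)\in\dom p$. It is
ordered by reverse inclusion. This forcing is ${<}\mu$-closed. Since
$\lambda^\mu=\lambda$, the $\Delta$-system lemma shows that it is
$\theta$-c.c. Given a generic filter, let $H$ be the set of
$(\alpha,\iota,\nu,\beta)$ such that some $p$ in the filter has
$(\alpha,\iota)\in\dom p$ and $p(\alpha,\iota)(\nu)=\beta$.

For each $\alpha<\theta$ the model $L[H]$ contains a map from $\mu$ onto
$(\ms{(\alpha+1)})^V$. Hence $L[H]$ contains $(\ms\theta)^V$, has the same
bounded subsets of $\mu$ as $V$, and satisfies CH and $\theta=\mu^+$. It
satisfies GCH from $\mu$ upward by condensation, since $H$ is coded by a subset
of $\mu^+$. If $\mu=\omega_2$ then it also satisfies $2^{\omega_1}=\omega_2$,
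because all of its subsets of $\omega_1$ lie in $V$. It remains to prove Chang's
conjecture in $L[H]$.

Using G\"odel pairing, regard $x\in\ms\theta$ as a list of $\mu$ triples
$(\alpha,\iota,y)$ with $\alpha,\iota<\theta$ and $y\in\ms\theta$. Say that $x$
\emph{codes} $p$ if the listed triples with $\iota<\mu$ form the graph of $p$.
Quantifiers over ordinals below $\theta$ can be written as disjunctions and
conjunctions. So there are canonical formulas which express, in terms of codes,
being a condition, extension, restriction, countable union, and bounds on the
domain of a condition.

The same is true of the forcing relation for $L_{\theta^+}[H]$. To see this,
let $\psi$ be a first order formula and let $\vec\alpha$ be a tuple from
$\theta$. Unwinding the relative constructible hierarchy turns the statement
\[
(L_{\theta^+}[H],\in,H)\models\psi(\vec\alpha,\mu,\theta)
\]
into an infinitary Boolean combination of the statements
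``$(\alpha,\iota,\nu,\beta)\in H$''. A condition forces such an atomic
statement if and only if no extension assigns a different value at
$(\alpha,\iota,\nu)$. It forces a negation if and only if no extension forces
the negated statement, and it forces a conjunction if and only if it forces
each conjunct. These clauses define a formula by a recursion which takes place
in $L_{\theta^{++}}$, uniformly in $\vec\alpha$. Taking a disjunction over
$\vec\alpha$, we obtain a canonical formula for the relation ``$x$ codes a
condition forcing $\psi(\vec\alpha,\mu,\theta)$'' between $x$ and $\vec\alpha$.

Let $Q$ be the set of conditions which have a code in $X$.

\begin{lemma}\label{lem:Q}
$Q$ has size at most $\omega_2$ and satisfies (a)--(c) of
Definition~\ref{def:ax}.
\end{lemma}

\begin{proof}
By clause~1 of the Main Lemma, if the union of countably many members of $Q$ is
a function then it belongs to $Q$. This gives (a) and (b).

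Let $Q_\xi=\{p\in Q\mid\dom p\subseteq\eta_\xi\times\mu\}$. Each member of
$Q_\xi$ has a code in $\ms{\eta_\xi}$, and hence has one in
$X\cap\ms{\eta_\xi}$. Thus $|Q_\xi|\le\omega_1$. If $p\in Q$, then the first
coordinates of $\dom p$ are bounded below $\theta$, and a bound can be found in
$X$. By clause~3, $Q=\bigcup_\xi Q_\xi$.

Write $p|\xi$ for $p\res(\eta_\xi\times\mu)$, which is in $Q$ if $p$ is. Since
$\cf(\eta_\xi)>\mu$, the first coordinates of its domain are bounded below
$\eta_\xi$, again by a member of $X$. So if $\cf(\xi)=\omega_1$ then
$p|\xi\in\bigcup_{\xi'<\xi}Q_{\xi'}$.

Now let $\seq{p_\xi\mid\xi<\omega_2}$ be given, and fix an injection
$h\colon Q\to\omega_2$. There is a club $C$ of ordinals $\xi$ such that
$h[Q_{\xi'}]\subseteq\xi$ and $p_{\xi'}\in Q_\xi$ for all $\xi'<\xi$. The
function $r(\xi)=h(p_\xi|\xi)$ is regressive on the members of $C$ of
cofinality $\omega_1$. Suppose that $\xi'<\xi$ are two such ordinals and
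$r(\xi')=r(\xi)$. Then $p_\xi|\xi\subseteq p_{\xi'}\in Q_\xi$, so
$p_\xi\cup p_{\xi'}$ is a function.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Suppose that some condition forces that $(\theta,\mu)\cc(\omega_2,\omega_1)$
fails in $L[H]$. This is a statement about $L_{\theta^+}[H]$, so by clause~1 of
the Main Lemma it is forced by some $p\in Q$. Let $\dot F$ name the least
counterexample in the canonical well order of $L[H]$. It is definable in
$(L_{\theta^+}[H],\in,H)$ from $\mu$ and $\theta$.

Set $Y=X\cap\theta$. For each $\vec\alpha\in Y^{<\omega}$, clause~1 shows that
\[
D_{\vec\alpha}=\{q\in Q\mid q\Vdash\dot F(\vec\alpha)=\beta
\text{ for some }\beta\in Y\}
\]
is dense in $Q$ below $p$. By Lemma~\ref{lem:Q} and $\Ax$ there is a filter
$g\subseteq Q$ which contains $p$ and meets all of these sets.

We claim that $q^*=\bigcup g$ is a condition in $\PP$. Its domain has size at
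most $\omega_2\cdot\mu=\mu$. Each $q\in Q$ has domain contained in
$\theta\times\epsilon$ for some $\epsilon\in Y\cap\mu$, and $Y\cap\mu$ is
bounded in $\mu$ because it has size $\omega_1$. This proves the claim.

The condition $q^*$ forces that $Y$ is closed under $\dot F$. But $Y\in L[H]$,
since $Y$ is the range of a member of $(\ms\theta)^V$. As $\otp(Y)=\omega_2$ and
$\omega_1\le\otp(Y\cap\mu)<\omega_2$, this contradicts the choice of $\dot F$.
\end{proof}

\section{The proof of the Main Lemma}

\subsection{Chains of extenders}

\begin{definition}
Let $j\colon V\to M$ be elementary with critical point $\kappa'>\mu$. Let $G$ be
a transitive set such that
$V_{\kappa'+\omega_1}\subseteq G\subseteq j(V_{\kappa'})$ and every subset of
$G$ of size at most $\kappa'$ belongs to $G$. The \emph{extender} derived from
$j$ and $G$ is the function $F$ which assigns to each $c\in G$ the ultrafilter
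\[
U(F,c)=\{Y\subseteq V_{\kappa'}\mid c\in j(Y)\}.
\]
We use the word extender only in this sense. We write $\kappa_F=\kappa'$ and
$G_F=G$, and $j_F\colon V\to\Ult(V,F)$ for the ultrapower embedding.
\end{definition}

As usual, $F$ is also derived from $j_F$ and $G_F$, and every member of
$\Ult(V,F)$ has the form $j_F(f)(c)$ with $c\in G_F$. The closure of $G_F$
implies that $\Ult(V,F)$ is closed under $\kappa_F$-sequences.

\begin{definition}
A \emph{chain} is a sequence $\vec F=\seq{F_\eta\mid\eta\in A}$ of extenders,
indexed by a countable set $A\subseteq\omega_1$, such that
$\kappa_{F_\zeta}\le\kappa_{F_\eta}$ and $F_\zeta\in G_{F_\eta}$ whenever
$\zeta<\eta$.

Its \emph{iteration} $i^{\vec F}\colon V\to M^{\vec F}$ is defined by recursion.
At stage $\eta\in A$ we apply $i^{\vec F\res\eta}(F_\eta)$ to
$M^{\vec F\res\eta}$, and at limits we take direct limits. For $c\in G_{F_\eta}$
we set $s_\eta(c)=i^{\vec F\res\eta}(c)$.
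\end{definition}

The generator $s_\eta(c)$ is fixed at all stages after $\eta$, because the
critical points in the chain do not decrease. If $\vec D\cat\vec F$ is a chain
then, by elementarity,
\begin{equation}\label{eq:cat}
i^{\vec D\cat\vec F}=i^{\vec D}(i^{\vec F})\circ i^{\vec D}
=i^{\vec D}\circ i^{\vec F},
\qquad
s^{\vec D\cat\vec F}_\eta(c)=i^{\vec D}(s^{\vec F}_\eta(c))
\end{equation}
for every index $\eta$ of $\vec F$.

\begin{lemma}\label{lem:basic}
Let $i\colon V\to M$ be the iteration of a chain $\vec F$.
\begin{enumerate}
\item If $\eta_1<\dots<\eta_n$, then
$(s_{\eta_1}(c_1),\dots,s_{\eta_n}(c_n))\in i(Y)$ if and only if $Y$ has measure
one for $U(F_{\eta_1},c_1)\otimes\dots\otimes U(F_{\eta_n},c_n)$.
\item Every member of $M$ has the form
$i(f)(s_{\eta_1}(c_1),\dots,s_{\eta_n}(c_n))$.
\item $M$ is well founded.
\item Suppose that $h\colon u\to M$, where the rank of $u$ is below all critical
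points of $\vec F$. Then there is one sequence
$\vec c\in\prod_\eta G_{F_\eta}$ such that each $h(w)$ has the form
$i(f_w)(\seq{s_\eta(c_\eta)\mid\eta\in a_w})$ with $a_w$ finite. Moreover $h$ is
a union of countably many functions in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clauses~1 and~2 follow from \eqref{eq:cat} by induction on the length of the
chain. For clause~2, consider an arbitrary generator
$b\in i^{\vec F\res\eta}(G_{F_\eta})$ at stage $\eta$. By the induction
hypothesis $b=i^{\vec F\res\eta}(c)(\vec s\,)$, where $\vec s$ is a tuple of
earlier generators and $c$ maps a finite power of $V_{\kappa_{F_\eta}}$ into
$G_{F_\eta}$. Then $c\in G_{F_\eta}$, so $b=s_\eta(c)(\vec s\,)$.

For clause~4, represent each $h(w)$ by clause~2, using $c^w_\eta$ at stage
$\eta$, and let $c_\eta=\seq{c^w_\eta\mid w\in u}$. Then $c_\eta\in G_{F_\eta}$
and $s_\eta(c_\eta)(w)=s_\eta(c^w_\eta)$. For each finite $a$, the restriction
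of $h$ to $\{w\mid a_w=a\}$ is definable in $M$ from $i(\seq{f_w\mid a_w=a})$
and finitely many generators.

In the same way, an infinite descending sequence of ordinals of $M$ would be
represented using a single $\vec c$. By clause~1, the descent would be witnessed
by countably many sets of measure one for finite products. Using countable
completeness, choose points $y_\eta$ by recursion on $\eta$ so that the sections
of all these sets at the points already chosen still have measure one.
Evaluating the representing functions at these points gives a descending
sequence of ordinals in $V$. This proves clause~3.
\end{proof}

Suppose that a transitive model $N$ of enough set theory contains $\vec F$ and
is closed under $\kappa_{F_\eta}$-sequences for every $\eta$. Then the iteration
of $\vec F$ computed in $N$ is $i^{\vec F}\res N$, because both use the same
functions. We use this fact without further mention.

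\subsection{The equivalence relation}\label{sec:equiv}

\begin{definition}
A \emph{pointed chain} is a sequence $\bF=\seq{(F_\eta,c_\eta)\mid\eta\in A}$
such that $\vec F$ is a chain and $c_\eta\in G_{F_\eta}$.

A \emph{name} over $A$ is a family $\tau=\seq{(a_w,f_w)\mid w\in u}$, where $u$
is $\mu$ or $\omega\times\mu$, each $a_w$ is a finite subset of $A$, and each
$f_w$ is a function with ordinal values. Its \emph{value} at $\bF$ is the
function $\tau[\bF]\colon u\to\Ord$ given by
\[
\tau[\bF](w)=i^{\vec F}(f_w)(\seq{s_\eta(c_\eta)\mid\eta\in a_w}).
\]
\end{definition}

The value of a name need not belong to $M^{\vec F}$. Indeed, by
Lemma~\ref{lem:basic}(4), every member of $\ms\Ord$ is the value of a name for
some choice of the points $c_\eta$.

\begin{definition}
For an extender $F$, $c\in G_F$ and $\eta<\omega_1$, define
\begin{align*}
\tp^0_\eta(F,c)&=\seq{U(F,(c,p))\mid p\in V_{\kappa_F+\omega\cdot\eta+1}},\\
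\tp^{n+1}_\eta(F,c)&=\{\tp^n_\eta(F,(c,d))\mid d\in G_F\}.
\end{align*}
Two pointed chains $\bF$ and $\bF'$ with the same index set $A$ are
\emph{equivalent via $k$} if $k\colon A\to\omega$ is finite-to-one and
\[
\tp^{k(\eta)}_\eta(F_\eta,c_\eta)=\tp^{k(\eta)}_\eta(F'_\eta,c'_\eta)
\quad\text{for all }\eta\in A.
\]
\end{definition}

If $(F,c)$ and $(F',c')$ have the same $\tp^n_\eta$ for some $n$, then by
projection they have the same $\tp^0_\eta$. In particular
$\kappa_F=\kappa_{F'}$ and $U(F,c)=U(F',c')$.

The set $\tp^n_\zeta(F,c)$ has rank below $\kappa_F+\omega\cdot(\zeta+1)$. Hence,
in a pointed chain, the sequence of earlier types is one of the parameters
allowed at stage $\eta$:
\begin{equation}\label{eq:param}
\seq{\tp^{k(\zeta)}_\zeta(F_\zeta,c_\zeta)\mid\zeta\in A\cap\eta}
\in V_{\kappa_{F_\eta}+\omega\cdot\eta+1}.
\end{equation}

The next lemma says that any one extender of a chain can be applied first. For a
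name $\sigma$, let $\sigma(c/\eta)$ be the name over $A\setminus\{\eta\}$
obtained by substituting $c$ for the argument with index $\eta$, in every
function of $\sigma$ which has that argument.

\begin{lemma}\label{lem:front}
Let $\bF$ be a pointed chain with iteration $i$, let $\eta$ be one of its
indices, and let $j=j_{F_\eta}\colon V\to M$. Then
$\bR=\bF_{<\eta}\cat j(\bF_{>\eta})$ is a pointed chain in $M$. If $r$ is its
iteration computed in $M$, then $r\circ j=i$, and
\[
s^{\bF}_\zeta(d)=
\begin{cases}
s^{\bR}_\zeta(d)&\text{if }\zeta<\eta,\\
r(d)&\text{if }\zeta=\eta,\\
s^{\bR}_\zeta(j(d))&\text{if }\zeta>\eta.
\end{cases}
\]
Consequently $\tau[\bF]=j(\tau)(c_\eta/\eta)[\bR]$ for every name $\tau$.
\end{lemma}

\begin{proof}
We have $\bF_{<\eta}\in G_{F_\eta}\subseteq j(V_{\kappa_{F_\eta}})$, while the
critical points of $j(\bF_{>\eta})$ are at least $j(\kappa_{F_\eta})$. So $\bR$
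is a pointed chain in $M$. Let $l$ and $m$ be the iterations of $\bF_{<\eta}$
and $\bF_{>\eta}$ in $V$. By \eqref{eq:cat}, $r=l\circ j(m)$, and therefore
$r\circ j=l\circ j\circ m=i$.

The case $\zeta<\eta$ is clear. If $d\in G_{F_\eta}$ then $j(m)$ fixes $d$, so
$r(d)=l(d)=s^{\bF}_\eta(d)$. For $\zeta>\eta$ both sides are equal to
$l(j(s^{\bF_{>\eta}}_\zeta(d)))$.
\end{proof}

\begin{lemma}[Invariance]\label{lem:inv}
Let $\bF$ and $\bF'$ be equivalent pointed chains, with iterations $i$ and $i'$.
For every formula $\varphi$ and every name $\tau$ for an assignment,
\[
\tau[\bF]\models i(\varphi)\iff\tau[\bF']\models i'(\varphi).
\]
\end{lemma}

\begin{proof}
We use induction on the rank $\rho$ of $\varphi$, simultaneously for all chains
and names. The atomic case follows from Lemma~\ref{lem:basic}(1), and the case
of negation is immediate. It remains to treat disjunctions and existential
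formulas, and by symmetry it is enough to argue from left to right.

Suppose that $\bF$ and $\bF'$ are equivalent via $k$, and that
$\tau[\bF]\models i(\varphi)$. Call a finite set $a$ of indices a \emph{support}
in the following circumstances.
\begin{itemize}
\item If $\varphi$ is a disjunction: some disjunct of $i(\varphi)$ which is true
of $\tau[\bF]$ has the form $i(g)(\seq{s_\eta(d_\eta)\mid\eta\in a})$, with
$d_\eta\in G_{F_\eta}$.
\item If $\varphi$ is existential: $k(\eta)>0$ for all $\eta\notin a$.
\end{itemize}
A support always exists, by Lemma~\ref{lem:basic}(2) in the first case and
because $k$ is finite-to-one in the second. We prove the following by induction
on $n<\omega$.
\begin{quote}
$(*)_{\rho,n}$\quad For all such $\varphi$ of rank $\rho$ and all such
$\bF,\bF',k,\tau$, if there is a support of size $n$ then
$\tau[\bF']\models i'(\varphi)$.
\end{quote}

\smallskip\noindent\textsc{The case $n=0$.}
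If $\varphi$ is a disjunction, then the true disjunct is $i(\psi)$ for a
disjunct $\psi$ of $\varphi$. The induction hypothesis for $\psi$ applies.

Suppose that $\varphi$ is $\exists v_m\in\ms\beta\,\psi$, and let
$y\in\ms{i(\beta)}$ be a witness. By Lemma~\ref{lem:basic}(4), $y$ is the value
of a name $\sigma$ at some points $d_\eta\in G_{F_\eta}$. We may assume that the
functions of $\sigma$ take values in $\beta$. Since $k(\eta)>0$ for every
$\eta$, there are $d'_\eta\in G_{F'_\eta}$ with
\[
\tp^{k(\eta)-1}_\eta(F_\eta,(c_\eta,d_\eta))
=\tp^{k(\eta)-1}_\eta(F'_\eta,(c'_\eta,d'_\eta)).
\]
The chains with these new points are equivalent via $k-1$. Combine $\tau$ and
$\sigma$ into one name, which reads the value of $v_m$ from $\sigma$ and the
second coordinates of the points, and reads the other variables from $\tau$ and
the first coordinates. The induction hypothesis for $\psi$ shows that the value
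of $\sigma$ at the points $d'_\eta$ is a witness for
$\tau[\bF']\models i'(\varphi)$.

\smallskip\noindent\textsc{From $n$ to $n+1$.}
Let $a$ be a support of size $n+1$. Pick $\eta\in a$, and let $j\colon V\to M$,
$\bR$ and $r$ be as in Lemma~\ref{lem:front}. By that lemma and the closure of
$M$, it is true in $M$ that $j(\tau)(c_\eta/\eta)[\bR]$ satisfies
$r(j(\varphi))$, with support $a\setminus\{\eta\}$. By elementarity $M$
satisfies $(*)_{j(\rho),n}$.

Let $p$ be the sequence of types in \eqref{eq:param}. It is the same for $\bF$
and $\bF'$, and it is computed correctly in any inner model containing the
relevant part of either chain. We claim that $M$ satisfies the following
statement.
\begin{quote}
Let $\mathbf L$ be any pointed chain on $A\cap\eta$ whose sequence of types, with
depths given by $k$, is $p$. If $\mathbf L\cat j(\bF'_{>\eta})$ is a pointed
chain, then the value of $j(\tau)(c_\eta/\eta)$ at this chain satisfies the
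image of $j(\varphi)$ under its iteration.
\end{quote}
Indeed, in $M$ any such chain is equivalent to $\bR$ via the restriction of $k$,
so $(*)_{j(\rho),n}$ applies.

This is a first order statement about the pair $(c_\eta,p)$, and all of its
other parameters are in the range of $j$. By \eqref{eq:param} and the equality
of types at $\eta$,
\[
U(F_\eta,(c_\eta,p))=U(F'_\eta,(c'_\eta,p)).
\]
So by \L o\'s's theorem the same statement holds of $(c'_\eta,p)$ in
$\Ult(V,F'_\eta)$, with $j_{F'_\eta}$ in place of $j$. Apply it there to
$\mathbf L=\bF'_{<\eta}$. By Lemma~\ref{lem:front} for $\bF'$, the conclusion is
that $\tau[\bF']\models i'(\varphi)$.
\end{proof}

\subsection{The action of an iteration on the ordinals}

\begin{lemma}\label{lem:comm}
Let $\vec F$ be a chain with least critical point $\kappa'$, and let
$\vec D\in V_{\kappa'}$ be a chain. Then $i^{\vec D}(i^{\vec F})$ and
$i^{\vec F}$ agree on the ordinals.
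\end{lemma}

\begin{proof}
Write $l=i^{\vec D}$, $i=i^{\vec F}$ and $N=M^{\vec F}$. Since $i$ fixes
$\vec D$ and its generators, $i(l)$ is the iteration of $\vec D$ computed in
$N$, and it has the same generators as $l$.

Consider the map $i(l)(h)(\vec s\,)\mapsto l(h)(\vec s\,)$, where $\vec s$ is a
tuple of generators of $\vec D$ and $h\in N$ is an ordinal valued function with
domain in $V_{\kappa'}$. By Lemma~\ref{lem:basic}(1,2) it is an order preserving
map from $\Ord$ to $\Ord$. By Lemma~\ref{lem:basic}(4) and countable
completeness, every such function in $V$ agrees with one in $N$ on a set of
measure one. So the map is onto, and hence is the identity.

Now let $\alpha=l(g)(\vec s\,)$ with $\dom g\in V_{\kappa'}$. Both $i$ and
$l(i)$ fix $\vec s$, so
\[
i(\alpha)=i(l)(i(g))(\vec s\,)=l(i(g))(\vec s\,)
=l(i)(l(g))(\vec s\,)=l(i)(\alpha).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:kunen}
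For every ordinal $\alpha$ there is $\nu<\kappa$ such that
$i^{\vec D}(\alpha)=\alpha$ for every chain $\vec D\in V_\kappa$ whose critical
points are above $\nu$.
\end{lemma}

\begin{proof}
Otherwise there are chains $\vec D_n\in V_\kappa$, each of which moves $\alpha$,
such that the critical points of $\vec D_n$ lie above the ranks of
$\vec D_0,\dots,\vec D_{n-1}$. After reindexing, their concatenation is a chain.
By Lemma~\ref{lem:comm}, the $n$th block of its iteration acts on the ordinals
as $i^{\vec D_n}$ does, and so moves $\alpha$. Let $\alpha_n$ be the image of
$\alpha$ under the map from the start of the $n$th block to the last model. Then
$\alpha_n>\alpha_{n+1}$ for all $n$, contradicting Lemma~\ref{lem:basic}(3).
\end{proof}

\begin{lemma}\label{lem:absorb}
Let $\vec F$ be a chain on $A$ whose critical points are all equal to $\kappa$.
Write $j_\eta=j_{F_\eta}$, and let $\zeta<\eta$ be in $A$.
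\begin{enumerate}
\item $i^{\vec F\res(\eta+1)}$ agrees with $j_\eta$ on the ordinals.
\item The iteration map from $M^{\vec F\res(\zeta+1)}$ to
$M^{\vec F\res(\eta+1)}$ agrees with $j_\zeta(j_\eta)$ on the ordinals.
\item Suppose that $B\subseteq A$ is cofinal in $A$ and $\zeta\in B$. Then the
iteration map from $M^{\vec F\res(\zeta+1)}$ to $M^{\vec F}$ agrees on the
ordinals with the corresponding map for the chain $\vec F\res B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\alpha$, take $\nu<\kappa$ from Lemma~\ref{lem:kunen}. In
$\Ult(V,F_\eta)$, every chain in $j_\eta(V_\kappa)$ with critical points above
$\nu$ fixes $j_\eta(\alpha)$. One such chain is $\vec F\res\eta$, so clause~1
follows from \eqref{eq:cat}.

The map in clause~2 is
$i^{\vec F\res(\zeta+1)}(i^{\vec F\res(\zeta,\eta]})$. By clause~1 and
elementarity, it agrees on the ordinals with
$i^{\vec F\res(\zeta+1)}(j_\eta)=i^{\vec F\res\zeta}(j_\zeta(j_\eta))$. Now
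apply Lemma~\ref{lem:comm} in $\Ult(V,F_\zeta)$, to the chains
$\seq{j_\zeta(F_\eta)}$ and $\vec F\res\zeta$.

For clause~3, the ordinals of either last model are, by clause~2, the direct
limit of copies of $\Ord$ under the maps $j_\xi(j_{\xi'})$ for $\xi<\xi'$ in
$B$. Both maps in question are the direct limit map from the copy with index
$\zeta$.
\end{proof}

\subsection{Definition of the set $X$}

Fix $j^*\colon V\to M^*$ with critical point $\kappa$ and
$V_{\kappa+\omega_1+2}\subseteq M^*$. Every member of $H_\theta$ is coded by a
subset of $V_{\kappa+\omega_1+1}$, so $H_\theta\subseteq j^*(V_\kappa)$.

By recursion on $\gamma<\theta$ choose transitive sets
$G_\gamma\subseteq H_\theta$ of size $\lambda$, and let $E_\gamma$ be the
extender derived from $j^*$ and $G_\gamma$. We require that $G_\gamma$ include
$V_{\kappa+\omega_1}$, contain all of its subsets of size at most $\kappa$, and
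contain $\gamma$ and $\seq{E_\beta\mid\beta<\gamma}$. This is possible because
$\lambda^\kappa=\lambda$. The sets $G_\gamma$ increase with $\gamma$. Write
$\vec E=\seq{E_\gamma\mid\gamma<\theta}$, $j_\gamma=j_{E_\gamma}$ and
$G_{<\gamma}=\bigcup_{\beta<\gamma}G_\beta$.

For countable $A\subseteq\theta$, the extenders $E_\eta$ with $\eta\in A$ form a
chain, whose iteration we denote by $i^A$. In names and types this chain is
indexed by the countable ordinal $\otp(A)$. Elsewhere it is convenient to keep
the indices from $A$, and to write $s^A_\eta(c)=i^{A\cap\eta}(c)$.

Fix $\Omega$ of cofinality greater than $\theta$ such that $V_\Omega$ is
$\Sigma_n$-elementary in $V$ for a sufficiently large $n$. Elementary submodels
of $V_\Omega$ are taken with respect to a fixed well order, and are required to
contain $\mu$ and $\vec E$. Let $\seq{W_\gamma\mid\gamma<\theta}$ be a
continuous increasing sequence of such submodels of size $\lambda$, where
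$\lambda\subseteq W_0$, and each $W_{\gamma+1}$ contains $\gamma$ and is closed
under $\kappa$-sequences.

The set of $\gamma$ with $W_\gamma\cap\theta=\gamma$ and
$\cf(\gamma)=\kappa^+$ is stationary in $\theta$. For such $\gamma$, the model
$W_\gamma$ is closed under $\kappa$-sequences and includes $G_{<\gamma}$. Using
CH, choose a countably closed $Z_\gamma\prec V_\Omega$ of size $\omega_1$ with
$\gamma\in Z_\gamma$. Then $Z_\gamma\cap W_\gamma\in W_\gamma$. By Fodor's lemma
this intersection has a constant value $Z$ on a stationary set. Let $I$ consist
of the first $\omega_2$ members of that set.

The model $Z\prec V_\Omega$ is countably closed and has size $\omega_1$. Put
$\beta_0=\sup(Z\cap\theta)$. For every $\eta\in I$ we have
\begin{gather}
Z\subseteq Z_\eta,\qquad Z_\eta\cap G_{<\eta}\subseteq Z,\label{eq:root}\\
i^A(\beta_0)<\eta\quad\text{for every countable }A\subseteq\eta.\label{eq:closed}
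\end{gather}
For \eqref{eq:closed}, note that $|i^A(\beta_0)|\le\lambda^\kappa=\lambda$ and
that $A,\beta_0\in W_\eta$. In particular $\beta_0<\min I$. Recall also that
$G_{<\eta}$ includes both $\eta$ and $V_{\kappa+\omega_1}$.

\begin{definition}
For countable $A\subseteq I$, let $X_A$ be the set of values
\[
\tau[\seq{(E_\eta,c_\eta)\mid\eta\in A}],
\]
where $\tau\in Z$ is a name with domain $\mu$ and
$c_\eta\in Z_\eta\cap G_\eta$ for each $\eta\in A$. Let
$X=\ms\theta\cap\bigcup_AX_A$.
\end{definition}

By CH, each $X_A$ has size at most $\omega_1$.

\subsection{Inserting extenders}

The value of a name usually changes when more extenders are inserted into the
chain. We show that the old value has a new name, which again lies in $Z$.

\begin{lemma}\label{lem:stable}
Suppose that $\gamma\le\theta$, $\cf(\gamma)>\kappa$, and
$f\colon(V_\kappa)^n\to\ms\Ord$. Then there are $\beta<\gamma$, $b\in G_\beta$
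and $g\colon(V_\kappa)^{n+1}\to\ms\Ord$ such that
\[
f(y)=i^B(g)(y,b)
\]
for all $y\in(V_\kappa)^n$ and all nonempty countable
$B\subseteq(\beta,\gamma)$. The ordinals occurring in the values of $g$ can be
taken to be at most the supremum of those occurring in the values of $f$.
\end{lemma}

\begin{proof}
First consider a single ordinal $\alpha$. Let
$k_\zeta\colon\Ult(V,E_\zeta)\to M^*$ be the factor map
$j_\zeta(g)(b)\mapsto j^*(g)(b)$. The ranges of these maps increase with
$\zeta$, and $k_\zeta(\alpha)$ is the $\alpha$th ordinal in the range. So
$k_\zeta(\alpha)$ is a nonincreasing function of $\zeta$, and is constant on
some interval $[\beta,\gamma)$. Write $\alpha=j_\beta(g)(b)$, where
$b\in G_\beta$ and $g\colon V_\kappa\to\alpha+1$. For
$\zeta\in[\beta,\gamma)$ we have
$k_\zeta(j_\zeta(g)(b))=k_\beta(\alpha)=k_\zeta(\alpha)$, and hence
$j_\zeta(g)(b)=\alpha$.

By increasing $\beta$ we can also arrange that
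$j_\zeta(j_\eta)(\alpha)=\alpha$ whenever $\beta<\zeta<\eta<\gamma$. If not,
there are $\zeta_0<\zeta_1<\cdots$ below $\gamma$ such that
$j_{\zeta_{2m}}(j_{\zeta_{2m+1}})$ moves $\alpha$ for every $m$. By
Lemma~\ref{lem:absorb}(2), the iteration along $\{\zeta_m\mid m<\omega\}$ then
moves $\alpha$ at infinitely many stages. As in Lemma~\ref{lem:kunen}, this
contradicts well foundedness.

Let $B\subseteq(\beta,\gamma)$ be countable and nonempty. Let $\zeta=\min B$, and
let $\pi$ be the iteration map from $\Ult(V,E_\zeta)$ to the last model of the
iteration along $B$. Choose $\eta<\gamma$ above $B$. Lemma~\ref{lem:absorb}(2),
applied to $B\cup\{\eta\}$, gives
$\alpha\le\pi(\alpha)\le j_\zeta(j_\eta)(\alpha)=\alpha$. Since $\pi$ fixes $b$,
\[
i^B(g)(b)=\pi(j_\zeta(g)(b))=\alpha.
\]

Now apply this to each ordinal $f(y)(\nu)$, obtaining $\beta_{y,\nu}$,
$b_{y,\nu}$ and $g_{y,\nu}$. Let $\beta<\gamma$ bound the $\kappa$ ordinals
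$\beta_{y,\nu}$, let $b\in G_\beta$ be the function
$(y,\nu)\mapsto b_{y,\nu}$, and set $g(y,z)(\nu)=g_{y,\nu}(z(y,\nu))$.
\end{proof}

\begin{lemma}\label{lem:coh}
If $A\subseteq A'$ are countable subsets of $I$, then $X_A\subseteq X_{A'}$.
\end{lemma}

\begin{proof}
For a set $Y$, let $T(Y,A)$ consist of the members of $\ms\Ord$ of the form
\[
i^A(f)(s^A_{\zeta_1}(c_1),\dots,s^A_{\zeta_n}(c_n)),
\]
where $f\in Y$, $\zeta_1<\dots<\zeta_n$ are in $A$, and
$c_m\in Z_{\zeta_m}\cap G_{\zeta_m}$.

A sequence $x$ belongs to $X_A$ if and only if there are a partition
$\seq{u_m\mid m<\omega}\in Z$ of $\mu$ and sequences $x_m\in T(Z,A)$ with
$x\res u_m=x_m\res u_m$. For one direction, partition the coordinates $w$ of a
name according to the finite set $a_w$. For the other, merge the countably many
points used at each $\eta\in A$ into one sequence; the countable closure of
$Z_\eta$ and $Z$ puts the merged point in $Z_\eta$ and the resulting name in
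$Z$. So it is enough to prove that $T(Z,A)\subseteq T(Z,A')$.

The induction needs a more general statement. Call $(N,Y,\gamma)$ a \emph{frame}
if
\begin{itemize}
\item $\gamma\in I\cup\{\theta\}$,
\item $N$ is a transitive set, closed under $\kappa$-sequences, which is
elementarily equivalent to $(V_\Omega,\in)$, and
\item $Y\prec N$, $Y$ contains $\mu$ and $\vec E\res\gamma$, and
$Y\cap G_{<\gamma}\subseteq Z$.
\end{itemize}
For example, $(V_\Omega,Z,\theta)$ is a frame.

\begin{claim}
If $(N,Y,\gamma)$ is a frame and $A\subseteq A'\subseteq I\cap\gamma$ are
countable, then $T(Y,A)\subseteq T(Y,A')$.
\end{claim}

We prove the claim for all frames at once, by induction on the least strict
upper bound of $A'$. It is trivial if $A'$ is empty.

\smallskip\noindent\textsc{Case 1} (some member of $A'$ lies above all of $A$).
Let $B$ be the set of such members and let $A''=A'\setminus B$. By the induction
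hypothesis $T(Y,A)\subseteq T(Y,A'')$. Let
$x=i^{A''}(f)(\vec s\,)\in T(Y,A'')$, where we may assume that $f\in Y$ maps
$(V_\kappa)^n$ into $\ms\Ord$.

The objects $\beta$, $b$ and $g$ given by Lemma~\ref{lem:stable} belong to $N$,
and $N$ verifies their defining property. Hence we can choose them in $Y$. Then
$\beta,b\in Y\cap G_{<\gamma}\subseteq Z$. It follows that $\beta<\min I$, and
that $b\in Z_\zeta\cap G_\zeta$ for $\zeta=\min B$. By \eqref{eq:cat},
\[
x=i^{A''}(i^B(g))(\vec s,i^{A''}(b))
=i^{A'}(g)(\vec s,s^{A'}_\zeta(b))\in T(Y,A').
\]

\noindent\textsc{Case 2} ($A$ and $A'$ have the same largest member $\eta$).
Set
\[
N'=j_\eta(N),\qquad
Y'=\{j_\eta(f)(c)\mid f\in Y,\ c\in Z_\eta\cap G_\eta\}.
\]
We check that $(N',Y',\eta)$ is a frame. The model $N'$ is closed under
$\kappa$-sequences because $N$ and $\Ult(V,E_\eta)$ are. We have $Y'\prec N'$
by the Tarski--Vaught test, since $Y$ contains the required Skolem functions on
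$V_\kappa$ and $Z_\eta\cap G_\eta$ is closed under pairing. Also $\mu\in Y'$ and
$\vec E\res\eta\in Z_\eta\cap G_\eta\subseteq Y'$.

Finally, suppose that $z=j_\eta(f)(c)\in Y'\cap G_{<\eta}$. Since
$z\in j_\eta(V_\kappa)$, we may assume that $f\in Y$ maps $V_\kappa$ into
$V_\kappa$. Then $f\in Y\cap G_0\subseteq Z$. So
$z\in Z_\eta\cap G_{<\eta}$, and $z\in Z$ by \eqref{eq:root}.

By \eqref{eq:cat},
\[
i^A(f)(\vec s,s^A_\eta(c))
=i^{A\cap\eta}\bigl(j_\eta(f)(\,\cdot\,,c)\bigr)(\vec s\,).
\]
Reading this equation in both directions gives $T(Y,A)=T(Y',A\cap\eta)$, and
likewise $T(Y,A')=T(Y',A'\cap\eta)$. Now apply the induction hypothesis to the
frame $(N',Y',\eta)$.

\smallskip\noindent\textsc{Case 3} ($A$ is cofinal in $A'$, and neither has a
largest member).
Let $x\in T(Y,A)$, and choose $\zeta\in A$ above the finitely many indices used
to represent $x$. Then $x=\pi(\bar x)$, where
$\bar x\in T(Y,A\cap(\zeta+1))$ and $\pi$ is the part of the iteration along $A$
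which follows stage $\zeta$. By the induction hypothesis
$\bar x\in T(Y,A'\cap(\zeta+1))$. Hence $\pi'(\bar x)\in T(Y,A')$, where $\pi'$
is the corresponding map for $A'$. The maps $\pi$ and $\pi'$ act on
$\mu$-sequences coordinatewise, and they agree on the ordinals by
Lemma~\ref{lem:absorb}(3). So $\pi'(\bar x)=x$.
\end{proof}

\subsection{Proof of the Main Lemma}

Let $\seq{\eta_\xi\mid\xi<\omega_2}$ enumerate $I$. Each $\eta\in I$ belongs to
$X$, since $\eta\in Z_\eta\cap G_\eta$ is itself a generator for the chain
$\seq{E_\eta}$. Constant names show that $\omega_1\subseteq X$.

\begin{proof}[Proof of clause~1]
Let $i$ be the iteration of any chain in $H_\theta$ whose critical points are
all $\kappa$. Then $|i(\alpha)|\le|\alpha|^\kappa\cdot\lambda$ for every
$\alpha$, and $i$ is continuous at ordinals of cofinality greater than $\kappa$.
So $i$ fixes $\mu$, $\theta$, $\theta^+$ and $\theta^{++}$, and therefore fixes
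every canonical formula. Every canonical formula also belongs to $Z$.

Let $\varphi$ and $x_1,x_2,\dots$ be given. By Lemma~\ref{lem:coh} all the $x_n$
lie in a single $X_A$. Merging points as before, we obtain a pointed chain
$\bF$ with extenders $E_\eta$ and points $c_\eta\in Z_\eta$, for $\eta\in A$,
and a name $\tau\in Z$ with $\tau[\bF]=(0,x_1,x_2,\dots)$.

Let $\delta=\otp(A)$, let $\eta(\zeta)$ be the $\zeta$th member of $A$, and fix
an injection $k\colon\delta\to\omega\setminus\{0\}$. By \eqref{eq:root},
\[
t_\zeta=\tp^{k(\zeta)}_\zeta(E_{\eta(\zeta)},c_{\eta(\zeta)})
\in Z_{\eta(\zeta)}\cap V_{\kappa+\omega_1}\subseteq Z.
\]
Since $Z$ is countably closed, it contains $k$ and
$\seq{t_\zeta\mid\zeta<\delta}$. By elementarity there is a pointed chain
$\bF'=\seq{(F'_\zeta,c'_\zeta)\mid\zeta<\delta}$ in $Z\cap H_\theta$ with these
types. It is equivalent to $\bF$ via $k$.

The assignment $\tau[\bF]$ satisfies the canonical formula
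$\exists v_0\in\ms\theta\,\varphi$. By Lemma~\ref{lem:inv}, so does
$\tau[\bF']$. By Lemma~\ref{lem:basic}(4) and elementarity, there are a name
$\sigma\in Z$, whose functions take values in $\theta$, and a sequence of points
$\seq{d'_\zeta\mid\zeta<\delta}\in Z$, such that the value of $\sigma$ at
$\seq{(F'_\zeta,d'_\zeta)\mid\zeta<\delta}$ is a witness.

The type $\tp^{k(\zeta)-1}_\zeta(F'_\zeta,(c'_\zeta,d'_\zeta))$ is a member of
$t_\zeta$, and it lies in $Z\subseteq Z_{\eta(\zeta)}$. So there is
$d_\zeta\in Z_{\eta(\zeta)}\cap G_{\eta(\zeta)}$ such that it equals
\[
\tp^{k(\zeta)-1}_\zeta(E_{\eta(\zeta)},(c_{\eta(\zeta)},d_\zeta)).
\]
Let $y$ be the value of $\sigma$ at
$\seq{(E_{\eta(\zeta)},d_\zeta)\mid\zeta<\delta}$. Then
$y\in X_A\cap\ms\theta$. The two chains with paired points are equivalent via
$k-1$, so a second application of Lemma~\ref{lem:inv} gives
$\varphi(y,x_1,x_2,\dots)$.
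\end{proof}

\begin{proof}[Proof of clause~2]
Let $\eta\in I$ and $x\in X\cap\ms\eta$. By Lemma~\ref{lem:coh}, $x\in X_A$ for
some $A$ containing $\eta$. Put $B=A\cap(\eta+1)$ and $C=A\setminus B$. We show
that $x\in X_B$. This suffices, because by CH there are at most $\omega_1$
countable subsets of $I\cap(\eta+1)$.

Let $x$ be the value of $\seq{(a_\nu,f_\nu)\mid\nu<\mu}\in Z$ at the points
$c_\zeta$. By \eqref{eq:cat},
\[
x(\nu)=i^B(h_\nu)(\vec s\,),\qquad\text{where}\quad
h_\nu(y)=i^C(f_\nu)(y,\vec t\,).
\]
Here $\vec s$ and $\vec t$ are the generators specified by $a_\nu$, computed in
the chains along $B$ and $C$ respectively, and $y$ ranges over a finite power of
$V_\kappa$.

Since $x(\nu)<\eta<j_\eta(\kappa)\le i^B(\kappa)$, the equation for $x(\nu)$
remains true if we replace by $0$ all values of $h_\nu$ which are at least
$\kappa$. Call the resulting function $\bar h_\nu$. For $\alpha<\kappa$,
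Lemma~\ref{lem:basic}(1) shows that $h_\nu(y)=\alpha$ if and only if
$\{z\mid f_\nu(y,z)=\alpha\}$ has measure one for the appropriate product of the
ultrafilters $U(E_\zeta,c_\zeta)$. Each of these ultrafilters is in $Z$ by
\eqref{eq:root}, and so is their sequence when it is indexed by $\otp(A)$.
Hence $\seq{\bar h_\nu\mid\nu<\mu}\in Z$, and $x\in X_B$.
\end{proof}

\begin{proof}[Proof of clause~3]
Let $\gamma$ be either $\theta$, or $\eta_\xi$ with $\cf(\xi)=\omega_1$, and let
$\alpha\in X\cap\gamma$. Write $Z_\theta=Z$. We claim that
\[
\alpha=i^B(h)(\vec s\,)
\]
for some countable $B\subseteq I\cap\gamma$, some generators $\vec s$, and some
ordinal valued $h\in Z_\gamma$ defined on a finite power of $V_\kappa$. For
$\gamma=\theta$ this follows from the definition of $X$. For $\gamma\in I$, the
proof of clause~2 gives $\alpha\in X_{B\cup\{\gamma\}}$ for some such $B$. We
can then take $h(y)=j_\gamma(f)(y,c)$, for suitable $f\in Z$ and
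$c\in Z_\gamma$.

Since $\cf(\gamma)>\kappa$, the values of $h$ below $\gamma$ are bounded by a
member of $Z_\gamma\cap\gamma$. By \eqref{eq:root} they are therefore below
$\beta_0$. As $\alpha<\gamma\le i^B(\gamma)$, it follows that
$\alpha<i^B(\beta_0)$. There is $\eta\in I\cap\gamma$ above the countable set
$B$, and $\alpha<\eta$ by \eqref{eq:closed}.
\end{proof}

This proves Lemma~\ref{lem:main}, and with it Theorem~\ref{thm:main}.

\section{Questions and problems}

We have not obtained an equiconsistency.

\begin{question}
What is the exact consistency strength of
$\mathrm{GCH}+(\omega_3,\omega_2)\cc(\omega_2,\omega_1)$?
\end{question}

By \cite{Sc2} and Theorem~\ref{thm:main}, it lies between
$o(\kappa)=\kappa^{+\omega}$ and a $(\kappa+\omega_1+2)$-strong cardinal. The
$\omega_1$ in the upper bound comes from \eqref{eq:param}, which requires the
parameters at each stage of a chain to include the sequence of all earlier
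types.

\begin{question}
Is $(\omega_3,\omega_2,\omega_1)\cc(\omega_2,\omega_1,\omega)$ consistent
relative to a strong cardinal?
\end{question}

This principle asks in addition that $Y\cap\omega_1$ be countable. Our
construction does not give such a set, because closure under countable sequences
puts every countable ordinal into $X$.

\end{document}
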